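\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\BB}{Bia{\l}ynicki-Birula}
\DeclareMathOperator{\Hilb}{Hilb}
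\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title[Hilbert schemes of points and exceptional groups]
{Singularities of the Hilbert scheme of points on a threefold
and bundles for exceptional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the singularities of $\Hilb_d\Aff^3$ at ideals with Betti numbers
$(1,6,8,3)$, $(1,8,9,2)$ and $(1,5,9,5)$, for all $d$. These are the smallest
Betti numbers of singular points. Up to smooth factors, the singularities are
exactly the finite products of deformation spaces of principal bundles on the
punctured four-dimensional disc, with group $E_7$ in the first case and $E_8$
in the other two.

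The deformation spaces of bundles carry group actions for which no symmetry of
the ideal is required. Using them, we show that the cone over the Cayley plane
occurs at an ideal with five generators, and that such ideals lie on components
whose dimensions differ by arbitrarily much.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The \BB{} decomposition~\cite{BB} converts a group action on a space into
information about its geometry. Jelisiejew and Sienkiewicz~\cite{JS}
constructed it for linearly reductive groups acting on singular schemes, with
the Hilbert scheme of points $\Hilb_d\Aff^n$ as the motivating example. In
higher dimensions this method has produced new components and arbitrarily bad
singularities up to retraction~\cite{Jel19,Jel20}. For $n=3$ much less is known.
The scheme $\Hilb_d\Aff^3$ is reducible for large $d$~\cite{Iar}, but few of its
singularities have been identified. Katz~\cite{Katz} found the cone over
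$\Gr(2,6)$ for $d=4$, Hu~\cite{Hu} treated further small values of $d$, and
Jelisiejew, Ramkumar and Sammartano~\cite{JRS} used linkage to find the same
cone in infinite families.

In this paper we let $d$ be arbitrary and bound the Betti numbers instead. We
work over $\CC$. Let $R=\CC[[x_1,x_2,x_3]]$, with maximal ideal $\mm$. If an
$\mm$-primary ideal $I$ has $m$ minimal generators and the socle of $R/I$ has
dimension $r$, then the Betti numbers of $R/I$ are $(1,m,m+r-1,r)$.
Weyman~\cite{Wey} attached to them the tree with one branch node and three arms,
which have $1$, $m-3$ and $r$ nodes. When this tree is a Dynkin diagram, there
is a structure theorem for $I$, due to Buchsbaum and Eisenbud~\cite{BE} in type
$D$ and to Guerrieri, Ni and Weyman~\cite{GNW} in general, and $[I]$ is a smooth
point of the Hilbert scheme. So the first singular points must be sought where
the tree is an \emph{affine} Dynkin diagram. There are three such cases, and to
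each we attach the simple group $G$ of adjoint type with this affine diagram:
\begin{equation}\label{eq:cases}
(m,r,G)=(6,3,E_7),\qquad (8,2,E_8),\qquad (5,5,E_8).
\end{equation}

Our main result describes all the singularities in these cases. Let $V$ be the
punctured spectrum of $\CC[[y_1,y_2,y_3,y_4]]$. A principal $G$-bundle $\cV$ on
$V$ has a finite-dimensional miniversal deformation space $D(\cV)$. Two formal
germs are \emph{smoothly equivalent} if they become isomorphic after
multiplying each by a smooth germ. We say that $I$ has \emph{format} $(m,r)$ if
it is $\mm$-primary, has at most $m$ generators, and the socle of $R/I$ has
dimension at most $r$.

\begin{theorem}[Singularities in the affine formats]\label{thm:main}
Let $(m,r,G)$ be one of the triples~\eqref{eq:cases}.
\begin{enumerate}
\item\label{it:one} For every ideal $I$ of format $(m,r)$ there are nontrivial
$G$-bundles $\cV_1,\dots,\cV_s$ on $V$, where $s\geq0$, such that the formal
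germ of $\Hilb_d\Aff^3$ at $[I]$ is smoothly equivalent to
\[
D(\cV_1)\times\dots\times D(\cV_s).
\]
\item\label{it:two} Every nonempty finite collection of nontrivial $G$-bundles
on $V$ arises in this way from an ideal of format $(m,r)$.
\end{enumerate}
\end{theorem}

The statement is scheme-theoretic, and the bundles are constructed directly
from a free resolution of $I$. Note the shift in dimension: the ideal lives in
three variables and the bundles in four.

Let us turn to consequences. A group of symmetries of $\cV$ acts on $D(\cV)$,
whether or not it acts on $I$. In particular, one can scale all four variables,
and one can use the centralizer in $G$ of the structure group of $\cV$. The
simplest example is the bundle of syzygies of $y_1,\dots,y_4$. Its structure
group $\SL_3$ commutes with $\SL_6$ in $E_7$ and with $E_6$ in $E_8$. For $E_7$
we recover the singularity found by Katz. For $E_8$ we obtain the following.

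\begin{theorem}\label{thm:cayley}
Let $C\subset\Aff^{27}$ be the cone over the Cayley plane $E_6/P_1$. For every
$s\geq1$ there is an $\mm$-primary ideal with five generators at which
$\Hilb_d\Aff^3$ is smoothly equivalent to the germ of $C^{s}$ at the origin.
\end{theorem}

For the cone over a bundle on $\PP^3$, the \BB{} cell of the scaling action can
be large. Instanton bundles give the next result. It shows that there is no
intermediate range of Betti numbers between smoothness and severe
reducibility.

\begin{theorem}\label{thm:gap}
Let $(m,r)$ be one of the three formats. For every $N$ there is an ideal $I$ of
format $(m,r)$ such that $[I]$ lies on two irreducible components of
$\Hilb_d\Aff^3$ whose dimensions differ by at least $N$.
\end{theorem}

At least one of these two components is not the smoothable one. Since Betti
numbers are semicontinuous, for $(m,r)=(5,5)$ its general member is locally
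defined by five equations.

Here is the idea behind Theorem~\ref{thm:main}. Away from the origin, a free
resolution of $R/I$ is locally split, so it is a torsor under the automorphism
group of a split complex. Up to a factor $\Gm$, this group is also the
automorphism group of a rigid $G$-bundle on a weighted projective line $\cP$.
Hence the resolution is the same thing as a family of $G$-bundles on $\cP$
parameterized by the punctured spectrum of $R$. At the two orbifold points of
$\cP$ this family recovers the terms of the resolution. Since these are free,
the family extends to $\Spec R\times\cP$ away from finitely many points, and the
$\cV_i$ are its restrictions to punctured neighbourhoods of those points. The
converse rests on one numerical fact: the nonrigid bundles on $\cP$ have
codimension at least three, so a general family over the punctured spectrum
avoids them.

The connection between resolutions of length three and Kac--Moody algebras is
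due to Weyman~\cite{Wey}. In the Dynkin case, Guerrieri, Ni and
Weyman~\cite{GNW} obtain the ideals by pulling back a Schubert variety of
codimension three, and our locus of nonrigid bundles is the affine counterpart
of that variety. Our proofs do not use their higher structure maps. The
splitting of deformations by weight goes back to Pinkham~\cite{Pin}, and its use
for Hilbert schemes follows~\cite{Jel19}. To our knowledge, the description by
singular bundles in four variables and the three theorems above have not
appeared in the literature. The method has limits. It uses the affine Weyl
group in an essential way and says nothing about larger Betti numbers. We do
not compute the lengths $d$ in our examples, and we do not decide whether
$\Hilb_d\Aff^3$ can have a component of dimension less than $3d$.

Section~\ref{sec:prelim} collects facts on torsors and their deformations.
Section~\ref{sec:line} treats bundles on $\cP$, and Section~\ref{sec:res}
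constructs the bundles $\cV_i$. The two parts of Theorem~\ref{thm:main} are
proved in Sections~\ref{sec:def} and~\ref{sec:real}. Section~\ref{sec:torus}
contains the proofs of Theorems~\ref{thm:cayley} and~\ref{thm:gap}.

\section{Preliminaries}\label{sec:prelim}

Put $X=\Spec R$ and $U=X\setminus\{\mm\}$. We use repeatedly that
$H^0(U,\cO)=R$, that $H^1(U,\cO)=0$, that $\operatorname{Pic}U=0$, and that $U$
is simply connected by purity of the branch locus. Torsors are \'etale locally
trivial, and we also call them bundles. The groups in~\eqref{eq:cases} satisfy
$G=\Aut(\fg)$, so a $G$-bundle $\cE$ is the same as the sheaf of Lie algebras
$\ad\cE$, which is a \emph{form} of $\fg$.

\begin{lemma}\label{lem:extend}
Let $Y$ be a connected regular scheme, and let $j\colon W\to Y$ be an open
subset with complement of codimension at least two. A form $\cA$ of a semisimple
Lie algebra $\fh$ on $W$ extends to a form on $Y$ if and only if $j_*\cA$ is
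locally free.
\end{lemma}
\begin{proof}
Necessity is clear. If $j_*\cA$ is locally free, the discriminant of its Killing
form is invertible in codimension one, hence everywhere. So all fibers are
semisimple. By Whitehead's lemma, the isomorphism class of a semisimple Lie
algebra is an open subscheme of the scheme of Lie brackets. Therefore $j_*\cA$
is a form of $\fh$.
\end{proof}

\begin{lemma}\label{lem:trivial}
Let $H$ be a connected semisimple group. An $H$-torsor $Q$ on $U$ is trivial if
the vector bundle $\ad Q$ is trivial.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:extend}, the induced $\Aut(\fh)$-torsor extends to $X$, so it
has a section. The quotient of $Q$ by the center of $H$ is open and closed in
this torsor. After translating by a constant element of $\Aut(\fh)$, we may
assume that the section lies in this quotient. It lifts to $Q$ because $U$ is
simply connected.
\end{proof}

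The next lemma is a standard argument of Lefschetz type, cf.~\cite{SGA2}.

\begin{lemma}\label{lem:lefschetz}
Let $B$ be a regular local ring with regular parameters $x_1,x_2,x_3,t$, and let
$\cA$ be a vector bundle on $W=\Spec B\setminus\{x_1=x_2=x_3=0\}$. If $\cA$ is
trivial on $W_0=W\cap\{t=0\}$, then $M=H^0(W,\cA)$ is a free $B$-module.
\end{lemma}
\begin{proof}
Dualizing a free resolution of a coherent extension of $\cA^\vee$, we get an
exact sequence $0\to\cA\to\cO^{n_0}\to\cO^{n_1}$ on $W$. Since $H^0(W,\cO)=B$
and $H^1(W,\cO)=0$, the module $M$ is a submodule of $B^{n_0}$ and $H^1(W,\cA)$
is a subquotient of $B^{n_1}$. So both are finitely generated. As
$H^1(W_0,\cA|_{W_0})=0$, multiplication by $t$ is surjective on $H^1(W,\cA)$,
and this module vanishes by Nakayama's lemma. Thus $M/tM=H^0(W_0,\cA|_{W_0})$ is
free over $B/t$. Since $t$ is a nonzerodivisor on $M$, the module $M$ is free.
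\end{proof}

For a torsor $Q$ under a linear algebraic group on a scheme or Deligne--Mumford
stack $W$, let $\Def(Q)$ be the functor of its deformations over
$W\times\Spec A$, where $A$ is a local Artinian $\CC$-algebra. Its tangent space
is $H^1(W,\ad Q)$, and it has a complete, functorial obstruction theory with
values in $H^2(W,\ad Q)$. If the tangent space is finite-dimensional, the
functor has a hull~\cite{Sch}, whose formal spectrum we denote by $D(Q)$. This
applies to $W=U$ and $W=V$. We use two standard facts.
\begin{itemize}
\item A morphism of such functors is smooth if it is surjective on tangent
spaces and induces a compatible injection on obstruction spaces.
\item Two functors with hulls which are related by a smooth morphism have
smoothly equivalent hulls, because a versal deformation is a smooth pullback of
a miniversal one.
\end{itemize}

\section{Principal bundles on weighted projective lines}\label{sec:line}

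Fix one of the triples~\eqref{eq:cases} and put $K=\CC^{m-1}$ and $F=\CC^r$. We
choose a fundamental coweight $\lambda\colon\Gm\to G$, in the numbering
of~\cite{Bou}, and coprime integers $a<b$, as in the table below. The coweight
gives a grading $\fg=\fg_{-b}\oplus\dots\oplus\fg_b$. Its centralizer $L$ has
derived group $L'=\SL(K)\times\SL(F)$, and $L/L'\simeq\Gm$. The last column
lists the positive graded pieces as $L'$-modules.
\[
\begin{array}{ccccl}
(m,r)&G&\lambda&(a,b)&\fg_1,\dots,\fg_b\\ \hline
(6,3)&E_7&\omega_5^\vee&(2,3)&\Lambda^2K\otimes F^\vee,\ \ K^\vee\otimes F,\ \ K\\
(8,2)&E_8&\omega_3^\vee&(3,4)&\Lambda^2K\otimes F,\ \ \Lambda^4K,\ \ K^\vee\otimes F,\ \ K\\
(5,5)&E_8&\omega_5^\vee&(3,5)&K\otimes\Lambda^2F,\ \ \Lambda^2K\otimes F^\vee,\ \
K^\vee\otimes F,\ \ \Lambda^3F,\ \ K
\end{array}
\]
In every case $2a>b$, $\fg_a=\Hom(K,F)$ and $\fg_b=K$. The subalgebras fixed by
$\lambda(\mu_a)$ and $\lambda(\mu_b)$ are therefore
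\begin{equation}\label{eq:subalgebras}
\fh_a=\fg_{-a}\oplus\fg_0\oplus\fg_a\simeq\fsl(F\oplus K),\qquad
\fh_b=\fg_{-b}\oplus\fg_0\oplus\fg_b\simeq\fsl(K\oplus\CC)\oplus\fsl(F),
\end{equation}
with their usual block gradings.

Let $\cP=[(\Aff^2\setminus0)/\Gm]$, where the coordinates $u,v$ have weights
$a,b$. The points $p_a=(1,0)$ and $p_b=(0,1)$ have stabilizers $\mu_a$ and
$\mu_b$. We call the other points \emph{ordinary}. We have
\begin{equation}\label{eq:cohomology}
H^0(\cP,\cO(j))=\CC[u,v]_j,\qquad
h^1(\cP,\cO(-j))=\#\{(i,i')\in\mathbb{Z}_{>0}^2\mid ai+bi'=j\}.
\end{equation}
A cocharacter $\nu$ of $G$ induces a $G$-bundle $\cE_\nu$ on $\cP$, in whose
adjoint bundle the root $\alpha$ contributes the summand $\cO(\alpha(\nu))$. Over
an algebraically closed field of characteristic zero, every $G$-bundle on $\cP$
has this form; this is the existence theorem for footballs of Martens and
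Thaddeus~\cite{MT}.

By~\eqref{eq:cohomology},
\begin{equation}\label{eq:rigid}
H^1(\cP,\ad\cE_\lambda)=0,\qquad
\fs:=H^0(\cP,\ad\cE_\lambda)=\fg_0\oplus\fg_au\oplus\fg_bv.
\end{equation}
An automorphism of $\cE_\lambda$ is a map $g\colon\Aff^2\to G$ with
$g(c\cdot z)=\lambda(c)g(z)\lambda(c)^{-1}$ for $c\in\Gm$. Scaling the argument
connects $g$ to the constant $g(0)\in L$. So the automorphism group is
connected, and it equals
\[
S=L\ltimes(\fg_a\oplus\fg_b).
\]
The second factor is commutative because $2a>b$.

The $G$-bundles on $\cP$ form an algebraic stack locally of finite
type~\cite[Theorem~1.2]{HR}, which is smooth since $H^2$ vanishes on $\cP$. The
conjugacy class of a homomorphism $\mu_a\to G$ or $\mu_b\to G$ is locally
constant in families. So the bundles for which these classes at $p_a$ and $p_b$
agree with those of $\cE_\lambda$ form an open and closed substack $\cB$.
By~\eqref{eq:rigid}, the bundle $\cE_\lambda$ gives an open substack
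$BS\subset\cB$.

\begin{proposition}\label{prop:codim}
The complement of $BS$ in $\cB$ has codimension at least three.
\end{proposition}
\begin{proof}
A bound on $h^0(\ad\cE_\nu)$ leaves finitely many $\nu$, so every quasi-compact
open substack of $\cB$ has finitely many points. The point $\cE_\nu$ has
codimension $\ell=h^1(\ad\cE_\nu)$. We must show that if $\cE_\nu\in\cB$, then
$\ell\geq3$ or $\nu$ is conjugate to $\lambda$.

Let $N$ be the coweight lattice, $\mathsf W$ the Weyl group and
$\widetilde{\mathsf W}=\mathsf W\ltimes N$. The \emph{walls} of
$N_{\mathbb R}$ are the hyperplanes on which a root takes a given integer value.
Choose integers $p,q$ with $pb-qa=1$ and put
\[
z_a(\nu)=p\nu/a,\qquad z_b(\nu)=q\nu/b,\qquad\text{so that}\qquad
z_a(\nu)-z_b(\nu)=\nu/(ab).
\]
Let $\alpha$ be a root with $j=\alpha(\nu)>0$. The map
$n\mapsto(nb-qj,\,pj-na)$ is a bijection from the integers with $qj/b<n<pj/a$ to
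the pairs counted in~\eqref{eq:cohomology}. Hence $\ell$ is the number of walls
which strictly separate $z_a(\nu)$ from $z_b(\nu)$.

The condition at $p_a$ says that $\nu$ is congruent modulo $aN$ to a
$\mathsf W$-conjugate of $\lambda$. So
$z_a(\nu)\in\widetilde{\mathsf W}z_a(\lambda)$, and likewise for $b$. The roots
which are integral at $z_a(\lambda)$ are those of $\fh_a$. Thus $z_a(\nu)$ is a
vertex of an alcove, and deleting its type from the affine Dynkin diagram leaves
the diagram of $\fh_a$. The same holds for $b$. By~\eqref{eq:subalgebras}, the
type $i_a$ of $z_a(\nu)$ is the node on the shortest arm, and the type $i_b$ of
$z_b(\nu)$ is the neighbour of the branch node on an arm with $r$ nodes. For
$E_7$ there are two such arms, and $\widetilde{\mathsf W}$ interchanges them. In
all cases $i_a$ and $i_b$ are distinct and not adjacent.

Take a shortest gallery from a closed alcove containing $z_a(\nu)$ to one
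containing $z_b(\nu)$. It crosses no wall twice. It crosses no wall through
either of the two points, since reflecting in such a wall would shorten it. So
its length is $\ell$. If $\ell>0$, minimality forces the first crossing to have
type $i_a$ and the last to have type $i_b$, so $\ell\geq2$. If $\ell=2$, then the
two simple reflections commute, so the same alcoves are joined by a gallery of
type $(i_b,i_a)$, which is impossible. Therefore $\ell=0$ or $\ell\geq3$.

If $\ell=0$, the two points are vertices of one alcove. By~\eqref{eq:rigid} this
also holds for $\lambda$. Some element of $\widetilde{\mathsf W}$ then maps the
pair $(z_a(\lambda),z_b(\lambda))$ to $(z_a(\nu),z_b(\nu))$. Taking differences
gives $\nu\in\mathsf W\lambda$.
\end{proof}

\section{Free resolutions as families of bundles}\label{sec:res}

\begin{definition}
An \emph{oriented complex} on a scheme $Y$ is an exact sequence of vector
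bundles
\[
0\to F_3\to F_2\to F_1\to\cO_Y\to0
\]
of ranks $r$, $m+r-1$, $m$, $1$, together with trivializations of $\det F_1$ and
$\det F_3$.
\end{definition}

Locally, such a complex is isomorphic to
$0\to F\to F\oplus K\to K\oplus\CC\to\CC\to0$, whose oriented automorphisms form
the group
\[
S_0=(\SL(K)\times\SL(F))\ltimes(\Hom(K,F)\oplus K)=L'\ltimes(\fg_a\oplus\fg_b).
\]
So oriented complexes are the same as $S_0$-torsors. The group $S_0$ is normal
in $S$, with quotient $\Gm$. For an $S_0$-torsor $P$ on $Y$, we twist
$\cE_\lambda$ by $P$ and obtain a $G$-bundle
\[
\cE(P)=P\times^{S_0}\cE_\lambda\quad\text{on } Y\times\cP.
\]

\begin{lemma}\label{lem:fibers}
The pullback of $\cE(P)$ along the section $p_a\colon Y\to Y\times\cP$ is
induced from the $\SL_{m+r-1}$-torsor of $F_2$. The $\mu_a$-invariant part of its
adjoint bundle is $\fsl(F_2)$. Similarly, the pullback along $p_b$ is induced
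from the $(\SL_m\times\SL_r)$-torsor of $(F_1,F_3)$, and the $\mu_b$-invariant
part of its adjoint bundle is $\fsl(F_1)\oplus\fsl(F_3)$.
\end{lemma}
\begin{proof}
The first pullback is induced from $P$ by the homomorphism $S_0\to G$ which
evaluates an automorphism at $(u,v)=(1,0)$. By~\eqref{eq:rigid}, its differential
kills $\fg_b$ and is the inclusion on $\operatorname{Lie}L'\oplus\fg_a$. Since
$S_0$ is connected, \eqref{eq:subalgebras} shows that the homomorphism factors as
$S_0\to\SL(F\oplus K)\to G$, where the first map is the action on the middle
term. The $\mu_a$-invariants of $\fg$ are $\fh_a$. The argument at $p_b$ is the
same.
\end{proof}

Now let $I$ have format $(m,r)$. Adding trivial summands to the minimal
resolution of $R/I$, we get a resolution
\begin{equation}\label{eq:resolution}
0\to R^r\to R^{m+r-1}\to R^m\to R.
\end{equation}
Its restriction to $U$ is a complex oriented by the standard bases. Let $P$ be
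the corresponding torsor. Let $\cA$ be the direct image of $\ad\cE(P)$ under
$U\times\cP\to X\times\cP$, which is a coherent reflexive sheaf. Let
$\Sigma\subset\{\mm\}\times\cP$ be the closed set where $\cA$ is not locally
free. By Lemma~\ref{lem:extend}, the bundle $\cE(P)$ extends to a $G$-bundle
$\cE$ on $(X\times\cP)\setminus\Sigma$, and it extends no further.

\begin{proposition}\label{prop:finite}
The set $\Sigma$ consists of finitely many ordinary points.
\end{proposition}
\begin{proof}
The map $v\mapsto(1,v)$ is an \'etale chart $\Aff^1\to\cP$ at $p_a$. Since $F_2$
is trivial, Lemma~\ref{lem:fibers} shows that $\ad\cE(P)$ is trivial on
$U\times\{0\}$. Lemma~\ref{lem:lefschetz}, applied to the local ring of
$X\times\Aff^1$ at $(\mm,0)$, gives $p_a\notin\Sigma$. In the same way
$p_b\notin\Sigma$. A proper closed subset of $\cP$ is finite.
\end{proof}

The complete local ring of $X\times\cP$ at $\sigma\in\Sigma$ is $R[[t]]$, where
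$t$ is a local coordinate on $\cP$. We identify its punctured spectrum with $V$,
and we let $\cV_\sigma$ be the pullback of $\cE$. These nontrivial bundles are
the ones in Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:rotation}
If the resolution~\eqref{eq:resolution} is not minimal, then $\Sigma$ is empty.
\end{proposition}
\begin{proof}
The resolution has a trivial summand in degrees $(2,1)$ or $(3,2)$. Scaling this
summand shows that $P$ does not change, up to isomorphism, when the
trivialization of $\det F_1$, respectively $\det F_3$, is multiplied by a
constant. Such a change twists $P$ by the automorphism of $S_0$ given by
conjugation with a scalar $c$ on $K$, respectively $F$. This automorphism fixes
$L'$ and multiplies $(\fg_a,\fg_b)$ by $(c^{-1},c)$, respectively $(c,1)$. So
$\cE(P)$ is isomorphic to its pullback under $(u,v)\mapsto(c^{-1}u,cv)$,
respectively $(cu,v)$, for every $c$. In both cases these automorphisms act
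transitively on the ordinary points of $\cP$. They preserve the finite set
$\Sigma$, so it is empty.
\end{proof}

Together with the next section, this recovers the known smoothness in types
$E_6$, $E_7$, $E_8$. It also shows that the ideals in Theorems~\ref{thm:cayley}
and~\ref{thm:gap} have Betti numbers exactly $(1,m,m+r-1,r)$.

\section{Comparison of deformation functors}\label{sec:def}

\begin{proof}[Proof of Theorem~\ref{thm:main}(\ref{it:one})]
Let $\mathrm{H}_I$ be the functor of embedded deformations of $R/I$. It is
prorepresented by the complete local ring of $\Hilb_d\Aff^3$ at $[I]$. Put
$W=(X\times\cP)\setminus\Sigma$. We show that all arrows in the diagram
\[
\mathrm{H}_I\xleftarrow{\ (1)\ }\Def(P)\xrightarrow{\ (2)\ }\Def(\cE(P))
\xleftarrow{\ (3)\ }\Def(\cE)\xrightarrow{\ (4)\ }
\prod_{\sigma\in\Sigma}\Def(\cV_\sigma)
\]
are smooth. Arrow (2) is given by twisting, and arrows (3) and (4) by
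restriction.

\emph{Arrow} (1). A deformation of $P$ over $A$ is an oriented complex on
$U\times\Spec A$. Since $H^1(U,\cO)=0$, the bases of the $F_i$ lift. So the global
sections form a complex of free $R\otimes A$-modules which
lifts~\eqref{eq:resolution}. Such a complex resolves an $A$-flat quotient of
$R\otimes A$, and this defines the arrow. Given a surjection $A'\to A$ and a flat
lift of the quotient to $A'$, the resolution lifts as well. The orientation
consists of two units of $R\otimes A$, and they also lift. So the arrow is
smooth.

\emph{Arrow} (2). By~\eqref{eq:rigid},
$H^i(U\times\cP,\ad\cE(P))=H^i(U,P\times^{S_0}\fs)$. The maps on tangent and
obstruction spaces come from the exact sequence
\[
0\to\ad P\to P\times^{S_0}\fs\to\cO_U\to0.
\]
As $H^1(U,\cO)=0$, the map on $H^1$ is surjective and the map on $H^2$ is
injective.

\emph{Arrow} (3). The complement of $U\times\cP$ in the regular stack $W$ has
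codimension three. So the cohomology of the vector bundle $\ad\cE$ with supports
in this complement vanishes in degrees at most two. Hence restriction is
bijective on $H^1$ and injective on $H^2$.

\emph{Arrow} (4). Let $j\colon W\to X\times\cP$ be the inclusion. For $i>0$ the
sheaf $R^ij_*\ad\cE$ is supported on $\Sigma$. By flat base change, its stalk at
$\sigma$ is $H^i(V,\ad\cV_\sigma)$. Quasi-coherent sheaves on $X\times\cP$ have no
cohomology above degree one. So the Leray spectral sequence shows that
\[
H^i(W,\ad\cE)\to\bigoplus_{\sigma}H^i(V,\ad\cV_\sigma)
\]
is surjective for $i=1$ and injective for $i=2$.

The same computations show that all tangent spaces in the diagram are
finite-dimensional. Therefore all the functors have hulls, and these are
smoothly equivalent.
\end{proof}

\section{Formal gluing and realization}\label{sec:real}

In this section we prove the second part of Theorem~\ref{thm:main}. Fix
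nontrivial $G$-bundles $\cV_1,\dots,\cV_s$ on $V$, with $s\geq1$. Choose distinct
ordinary points $\sigma_i\in\cP$ with local coordinates $t_i$, regard them as
points of $\{\mm\}\times\cP$, and identify $V$ with the punctured spectrum of
$R[[t_i]]$. Call a $G$-bundle on
$(X\times\cP)\setminus\{\sigma_1,\dots,\sigma_s\}$ \emph{admissible} if it
restricts to $\cV_i$ at each $\sigma_i$ and its fibers over $U$ lie in $\cB$.

\begin{lemma}\label{lem:glue}
There is an admissible bundle.
\end{lemma}
\begin{proof}
The Lie algebra $M_i=H^0(V,\ad\cV_i)$ is a finite $R[[t_i]]$-module. Put
$X_n=\Spec R/\mm^n$. The pullback of $\cV_i$ to $\Spec\CC((t_i))$ is trivial by
Steinberg's theorem~\cite[Theorem~1.9]{Ste}. Since $G$ is smooth, a
trivialization lifts compatibly to all $X_n\times\Spec\CC((t_i))$. Also trivialize
$\cE_\lambda$ near $\sigma_i$.

Using these trivializations, formal gluing~\cite[Theorem~2.6]{Art} joins the
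modules $M_i/\mm^nM_i$ to the pullback of $\ad\cE_\lambda$ on
$X_n\times(\cP\setminus\{\sigma_1,\dots,\sigma_s\})$. We get a compatible system
of coherent sheaves of Lie algebras on the stacks $X_n\times\cP$. By
Grothendieck's existence theorem~\cite[Theorem~1.4]{Ols}, it comes from a
coherent sheaf of Lie algebras $\cA$ on $X\times\cP$.

The completion of $\cA$ at $\sigma_i$ is $M_i$. At every other closed point,
$\cA$ is locally free with fiber $\fg$. Every point of $X\times\cP$ specializes to
a closed point, so $\cA$ is a form of $\fg$ away from the $\sigma_i$. The
conjugacy classes at $p_a$ and $p_b$ are constant along $X$, and over $\mm$ they
are those of $\cE_\lambda$.
\end{proof}

\begin{proposition}\label{prop:generic}
There is an admissible bundle all of whose geometric fibers over $U$ are
isomorphic to $\cE_\lambda$.
\end{proposition}
\begin{proof}
Let $\cA$ be the sheaf constructed above, and let $\cA_0$ be its restriction to
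$\{\mm\}\times\cP$. Choose distinct ordinary points $\rho_1,\dots,\rho_n$, other
than the $\sigma_i$, such that $H^1(\cP,\cA_0(\sum\rho_j))=0$. Let $w_j$ be a
local coordinate at $\rho_j$, and trivialize the $G$-bundle over $R[[w_j]]$. Then
the map from principal parts
\begin{equation}\label{eq:principal}
\bigoplus_j\fg\cdot w_j^{-1}\to H^1(\cP,\cA_0)
\end{equation}
is surjective.

Let $(e_l)$ be a basis of $\fg$ consisting of nilpotent elements, and let $\Gamma$
be the affine space with coordinates $\gamma_{jl}$. Pull $\cA$ back to
$X\times\Gamma\times\cP$, and change its gluing along each divisor
$X\times\Gamma\times\rho_j$ by the loop
\[
g_j=\prod_l\exp(\gamma_{jl}\,e_l/w_j).
\]
We obtain a coherent sheaf $\cA_\Gamma$. It gives an admissible bundle for every
$\gamma\in\Gamma(\CC)$, and it equals $\cA$ at $\gamma=0$. Let $\pi$ be the
projection to $X\times\Gamma$. The logarithmic derivatives of the $g_j$ are
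principal parts of $\cA_\Gamma$, so they define a map of coherent sheaves on
$X\times\Gamma$,
\[
\kappa\colon T_{X\times\Gamma/X}\to R^1\pi_*\cA_\Gamma.
\]
Since $R^1\pi_*$ is the top direct image, it commutes with base change. At
$(\mm,0)$ the map $\kappa$ is~\eqref{eq:principal}. Hence $\kappa$ is surjective
on an open neighbourhood $\Omega$ of $(\mm,0)$.

Over $\Omega^\circ=\Omega\cap(U\times\Gamma)$ we have a family of $G$-bundles on
$\cP$, and $\kappa$ is its Kodaira--Spencer map relative to $U$. So the morphism
$\Omega^\circ\to U\times\cB$ is smooth. By Proposition~\ref{prop:codim}, the set
$Z^\circ\subset\Omega^\circ$ where the fiber is not $\cE_\lambda$ has codimension
at least three.

Let $Z\subset X\times\Gamma$ be the union of the closure of $Z^\circ$ and the
complement of $\Omega$. The generic point of $\{\mm\}\times\Gamma$ lies in
$\Omega$. It has codimension three and does not lie in $Z^\circ$, so it is not a
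specialization of a point of $Z^\circ$. Thus it does not lie in $Z$, and there is
$\gamma\in\Gamma(\CC)$ with $(\mm,\gamma)\notin Z$. The closed subset
$Z\cap(X\times\gamma)$ of the local scheme $X$ misses the closed point, so it is
empty. The bundle given by $\gamma$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(\ref{it:two})]
Let $\cE$ be as in Proposition~\ref{prop:generic}. Its classifying map
$U\to\cB$ factors through $BS$, and so it gives an $S$-torsor on $U$. Since
$S/S_0=\Gm$ and $\operatorname{Pic}U=0$, this torsor is induced from an
$S_0$-torsor $P$. Thus $\cE|_{U\times\cP}\simeq\cE(P)$.

Let $F_\bullet$ be the oriented complex of $P$. The bundle $\cE$ is defined along
$X\times p_a$ and $X\times p_b$. By Lemma~\ref{lem:fibers}, the bundles
$\fsl(F_2)$ and $\fsl(F_1)\oplus\fsl(F_3)$ extend to vector bundles on $X$, so
they are trivial. By Lemma~\ref{lem:trivial}, all $F_i$ are trivial. Taking global
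sections and choosing bases compatible with the orientation, we get a complex
of the form~\eqref{eq:resolution} which is exact on $U$. Its length equals the
depth of $R$, so by the acyclicity lemma it resolves a module $R/I$ of finite
length.

If $I$ were the unit ideal, the complex would be split and $\cE$ would extend
across $\sigma_1$. So $I$ has format $(m,r)$. By construction, its set $\Sigma$ is
$\{\sigma_1,\dots,\sigma_s\}$ and $\cV_{\sigma_i}\simeq\cV_i$.
\end{proof}

\section{Torus actions and \BB{} cells}\label{sec:torus}

Let $\pi\colon V\to\PP^3$ be the projection. For a vector bundle $E$ on $\PP^3$
and $i\geq1$ we have
\[
H^i(V,\pi^*E)=\bigoplus_{j\in\mathbb Z}H^i(\PP^3,E(j)).
\]
The same formula holds on $\Aff^4\setminus0$. More generally, restricting a
bundle from $\Aff^4\setminus0$ to $V$ does not change $H^1$ and $H^2$, so it does
not change the hull.

\subsection{The Cayley plane}

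A root subgroup $\SL_3\subset G$ of type $A_2$ gives the classical decomposition
\[
\fg=\fsl_3\oplus\mathfrak z\oplus(\CC^3\otimes J)\oplus(\Lambda^2\CC^3\otimes J^\vee).
\]
For $E_7$ we have $\mathfrak z=\fsl_6$ and $J=\Lambda^2\CC^6$. For $E_8$ we have
$\mathfrak z=\mathfrak e_6$ and $\dim J=27$. The bracket of $e\otimes v$ and
$e'\otimes v$ is $(e\wedge e')\otimes v^\#$, where $v^\#$ is the gradient of the
invariant cubic on $J$. The components of $v^\#$ generate the ideal of the cone
$C_J\subset J$ of highest weight vectors. This is the cone over $\Gr(2,6)$,
respectively over the Cayley plane.

\begin{proposition}\label{prop:koszul}
Let $\cV$ be the $G$-bundle induced from the $\SL_3$-bundle
$\Omega=\ker((y_1,\dots,y_4)\colon\cO^4\to\cO)$. Then $D(\cV)$ is the germ of
$\Aff^4\times C_J$ at the origin.
\end{proposition}
\begin{proof}
We have $\Omega=\pi^*\Omega^1_{\PP^3}$. By the Euler sequence and Serre duality,
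the nonzero contributions to $H^1(V,\ad\cV)$ and $H^2(V,\ad\cV)$ come from
\begin{align*}
H^1(V,\Omega)&=\CC h,&
H^1(V,\End\Omega)&=H^1(\PP^3,\End\Omega^1(-1))=\CC^4,\\
H^2(V,\Lambda^2\Omega)&=\CC h^2,&
H^2(V,\End\Omega)&=H^2(\PP^3,\End\Omega^1(-3))=\CC^4,
\end{align*}
where $h$ is the hyperplane class. The first space $\CC^4$ consists of the
translations $y\mapsto y+\xi$.

Let $\Gm$ act with weight $3$ on $\Aff^4$, with weight $1$ on the fibers of
$\cO^4$, and with weight $4$ on the fibers of $\cO$. This preserves the
trivialization of $\det\Omega$, so $\cV$ is equivariant. The hull is therefore
graded~\cite{Pin,Rim}. It has coordinates $\xi\in\CC^4$ of degree $3$ and $v\in J$
of degree $4$. Its equations have degree $8$, with values in $h^2\otimes J^\vee$,
and degree $9$, with values in $\CC^4$.

A polynomial of degree $8$ is a quadratic form in $v$. So the first equations
are given exactly by the primary obstruction $[h\otimes v,h\otimes v]$, which is
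a nonzero multiple of $h^2\otimes v^\#$. A polynomial of degree $9$ is a cubic form
in $\xi$. These forms vanish, because the translations give a deformation over
$\CC[[\xi]]$ which induces the identity on this part of the tangent space.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cayley}]
Apply Theorem~\ref{thm:main} for $(5,5,E_8)$ to $s$ copies of the bundle in
Proposition~\ref{prop:koszul}.
\end{proof}

\subsection{Two bounds for cones}

Let $\widetilde\cE$ be a $G$-bundle on $\PP^4$, let $\cE$ be its restriction to
$\PP^3=\{y_5=0\}$, and let $\cV=\pi^*\cE$. The \emph{codimension} of a component
of $D(\cV)$ means $\dim H^1(V,\ad\cV)$ minus the dimension of the component. The
first bound comes from the deformations of nonnegative weight, which form the
formal \BB{} cell of the scaling action. We construct them on the blow-up.

\begin{lemma}\label{lem:cell}
The space $D(\cV)$ has a component of codimension at most
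\[
\sum_{j<0}h^1(\PP^3,\ad\cE(j))+\sum_{j\geq0}h^2(\PP^3,\ad\cE(j)).
\]
\end{lemma}
\begin{proof}
Let $\cV^+$ be the pullback of $\cE$ to the blow-up of
$\Spec\CC[[y_1,\dots,y_4]]$ at the origin. For $i\geq1$ we have
$H^i(\ad\cV^+)=\bigoplus_{j\geq0}H^i(\PP^3,\ad\cE(j))$. Restriction to $V$ gives a
map $D(\cV^+)\to D(\cV)$ which is injective on tangent spaces, hence a closed
immersion. Finally, $\dim D(\cV^+)\geq h^1(\ad\cV^+)-h^2(\ad\cV^+)$.
\end{proof}

The second bound comes from the deformation of negative weight given by
$\widetilde\cE$.

\begin{lemma}\label{lem:arc}
The space $D(\cV)$ has a component of codimension at least
$h^2(\PP^4,\ad\widetilde\cE(-2))$.
\end{lemma}
\begin{proof}
Write the hull as $B/\mathfrak a$, where $B=\CC[[z_1,\dots,z_e]]$ and
$e=\dim H^1(V,\ad\cV)$. Put $V_n=V\times\Spec\CC[t]/t^n$. The pullbacks $\cV_n$ of
$\widetilde\cE$ under $(y,t)\mapsto[y:t]$ form a formal deformation of $\cV$. It
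is induced by a homomorphism $\varphi\colon B/\mathfrak a\to\CC[[t]]$. Let $\rho$
be the rank over $\CC((t))$ of the Jacobian matrix of generators of
$\mathfrak a$, evaluated along $\varphi$.

Let $\mathfrak q$ be the kernel of $B\to\CC[[t]]$. Then $\rho$ of the generators
are linearly independent in
$\mathfrak qB_{\mathfrak q}/\mathfrak q^2B_{\mathfrak q}$, so they are part of a
regular system of parameters of $B_{\mathfrak q}$. Hence every minimal prime of
$\mathfrak a$ contained in $\mathfrak q$ has height at least $\rho$. It remains to
bound $\rho$ from below.

The kernel of the Jacobian matrix is a direct summand of $\CC[[t]]^e$ of rank
$e-\rho$. Its reduction modulo $t$ is therefore a subspace of codimension $\rho$
in $H^1(V,\ad\cV)$. An element of the kernel extends $\varphi$ to a homomorphism
into $\CC[[t]][\varepsilon]/\varepsilon^2$, and so it gives a first-order
deformation of every $\cV_n$. Thus the subspace lies in the image of
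$H^1(V_n,\ad\cV_n)$ for every $n$.

Let $H_n=\{y_5^n=0\}\subset\PP^4$, so that
$H^1(V_n,\ad\cV_n)=\bigoplus_jH^1(H_n,\ad\widetilde\cE(j))$. Only finitely many $j$
contribute to $H^1(V,\ad\cV)$. For these $j$ and large $n$ we have
$H^2(\PP^4,\ad\widetilde\cE(j-n))=0$, so every class on $H_n$ lifts to $\PP^4$.
Consequently
\begin{align*}
\rho&\geq\sum_j\dim\operatorname{coker}\bigl(H^1(\PP^4,\ad\widetilde\cE(j))\to
H^1(\PP^3,\ad\cE(j))\bigr)\\
&=\sum_j\dim\ker\bigl(y_5\colon H^2(\PP^4,\ad\widetilde\cE(j-1))\to
H^2(\PP^4,\ad\widetilde\cE(j))\bigr).
\end{align*}
The groups $H^2(\PP^4,\ad\widetilde\cE(j))$ vanish for large $j$, so the last sum
is at least the dimension of any one of them.
\end{proof}

\subsection{Instantons}

The bundles in the next lemma are special instanton bundles of the kind studied
in~\cite{OS} and, on $\PP^3$, in~\cite{HN}. We include the construction, since we
need its cohomology.

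\begin{lemma}\label{lem:instanton}
For every $n\geq1$ there is a rank four bundle $E$ on $\PP^4$, with trivial
determinant, such that the following hold.
\begin{enumerate}
\item We have $h^2(\PP^4,\End E(-2))\geq n^2$.
\item Let $T$ be one of $E$, $E^\vee$, $E\otimes E$, $\End E$, restricted to
$\PP^3$. Then $h^1(T(j))=0$ for $j\leq-3$, and $\sum_{j<0}h^1(T(j))\leq10n+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A_i$ be the space of binary forms of degree $i$, and fix $0\neq w\in A_1$. A
general four-dimensional subspace $\Lambda\subset A_{n+3}$ is very ample on
$\PP^1$, and the pencil $\Lambda_0=\{h\in A_{n+1}\mid w^2h\in\Lambda\}$ has no
base points. On the space $\PP^5$ of pairs $(f,g)\in A_2^2$, consider the complex
\begin{equation}\label{eq:monad}
A_{n-1}\otimes\cO(-1)\xrightarrow{\ (f,g)\ }A_{n+1}^2\otimes\cO
\xrightarrow{\ (g,-f)\ }(A_{n+3}/\Lambda)\otimes\cO(1).
\end{equation}
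The first map is injective on every fiber. The image of $(g,-f)$ in $A_{n+3}$
consists of all multiples of $\gcd(f,g)$, which has degree at most two. Since
$\Lambda$ is very ample, the second map is surjective. So the middle cohomology
of~\eqref{eq:monad} is a rank four bundle with trivial determinant. Let
$\PP^3\subset\PP^5$ be the locus where $w$ divides $f$ and $g$, and let $E$ be the
restriction of this bundle to a hyperplane $\PP^4\supset\PP^3$.

On $\PP^3$ write $(f,g)=(wf',wg')$. Replacing $A_{n+1}$ by $wA_n$ gives a
subcomplex of~\eqref{eq:monad}, isomorphic to
\[
A_{n-1}\otimes\cO(-1)\xrightarrow{\ (f',g')\ }A_n^2\otimes\cO
\xrightarrow{\ (g',-f')\ }(A_{n+1}/\Lambda_0)\otimes\cO(1).
\]
Its last map is surjective because $\Lambda_0$ has no base points. Its middle
cohomology is a rank two bundle $E_0\simeq E_0^\vee$, and there is an exact
sequence $0\to E_0\to E|_{\PP^3}\to\cO^2\to0$.

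The cokernel of $(f',g')$ has rank $n+2$ and degree $n$. Its map to
$A_{n+1}\otimes\cO(1)$ therefore has a determinant of degree two. This map drops
rank by one along the smooth quadric $Q=\{f'\wedge g'=0\}$, and its cokernel is
$\cO_Q(n+2,1)$. So $E_0$ is the kernel of
$\Lambda_0\otimes\cO(1)\to\cO_Q(n+2,1)$. Dualizing, we get
\begin{equation}\label{eq:thooft}
0\to\cO(-1)^2\to E_0\to\cO_Q(-n,1)\to0.
\end{equation}

Let $j<0$. By~\eqref{eq:thooft}, $h^0(E_0(j))=0$, and $h^1(E_0(j))$ equals $n$ for
$j=-1$ and zero otherwise. The restriction $E_0|_Q$ is an extension of
$\cO_Q(-n,1)$ by $\cO_Q(n,-1)$. So $E_0\otimes E_0(j)$ has a filtration with
quotients
\[
E_0(j-1)^2,\qquad\cO_Q(j,j),\qquad\cO_Q(j-2n,j+2).
\]
None of these has sections, and only the last has nonzero $H^1$. Its dimension is
$4n$ for $j=-1$, it is $2n+1$ for $j=-2$, and it is zero otherwise. Each bundle
$T$ is filtered by at most one copy of $E_0\otimes E_0$, at most four copies of
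$E_0$, and trivial bundles. This proves~(2).

It also shows that $\End E(j)$ has no sections on $\PP^3$ for $j<0$, and hence
none on $\PP^4$. With Serre duality, $\End E(-2)$ has $h^0=h^4=0$, so its $h^2$ is
at least its Euler characteristic. In $K_0(\PP^4)$ we have
$[E]=[E^\vee]=4-n\eta$, where
$\eta=[\cO(1)]+[\cO(-1)]-2=[\cO_{\PP^2}(1)]$. Now
$\chi(\cO(-2))=\chi(\eta(-2))=0$, while $\eta^2$ is the class of a point. Thus
$\chi(\End E(-2))=n^2$, which proves~(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $\SL_4\to G$ correspond to a subdiagram of type $A_3$, and let
$\widetilde\cE$ be the $G$-bundle induced from the bundle $E$ of
Lemma~\ref{lem:instanton}. Since $G$ is simply laced, a root of $G$ which is not a
root of $\SL_4$ takes only the values $0$ and $\pm1$ on the coroots of $\SL_4$. So
$\fg$ is a direct sum of $\fsl_4$ and of trivial and fundamental representations.
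Accordingly, $\ad\widetilde\cE$ is a direct sum of $\fsl(E)$ and of copies of
$\cO$, $E$, $\Lambda^2E$ and $E^\vee$.

By Lemma~\ref{lem:instanton}(2), $\sum_{j<0}h^1(\ad\cE(j))\leq cn$, where the
constant $c$ depends only on $G$. By the same lemma and Serre duality,
$h^2(\ad\cE(j))=h^1(\ad\cE(-4-j))=0$ for $j\geq0$. So Lemma~\ref{lem:cell} gives a
component of $D(\cV)$ of codimension at most $cn$. Lemma~\ref{lem:arc} and
Lemma~\ref{lem:instanton}(1) give one of codimension at least $n^2$. In particular
$\cV$ is nontrivial. Choose $n$ with $n^2-cn\geq N$.

By Theorem~\ref{thm:main}, the space $D(\cV)$ is smoothly equivalent to the germ of
$\Hilb_d\Aff^3$ at an ideal $I$ of format $(m,r)$. Smooth equivalence preserves
the differences between dimensions of components. The components of the formal
germ have the same dimensions as the irreducible components of $\Hilb_d\Aff^3$
through $[I]$. This proves the theorem.
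\end{proof}

\begin{thebibliography}{GNW}

\bibitem[Art]{Art} M.~Artin, \emph{Algebraization of formal moduli II. Existence
of modifications}, Ann. of Math. 91 (1970), 88--135.

\bibitem[BB]{BB} A.~Bia{\l}ynicki-Birula, \emph{Some theorems on actions of
algebraic groups}, Ann. of Math. 98 (1973), 480--497.

\bibitem[Bou]{Bou} N.~Bourbaki, \emph{Groupes et alg\`ebres de Lie}, Chapitres
4--6, Hermann, 1968.

\bibitem[BE]{BE} D.~Buchsbaum and D.~Eisenbud, \emph{Algebra structures for finite
free resolutions, and some structure theorems for ideals of codimension 3},
Amer. J. Math. 99 (1977), 447--485.

\bibitem[GNW]{GNW} L.~Guerrieri, X.~Ni and J.~Weyman, \emph{An ADE correspondence
for grade three perfect ideals}, arXiv:2407.02380.

\bibitem[HR]{HR} J.~Hall and D.~Rydh, \emph{Coherent Tannaka duality and
algebraicity of Hom-stacks}, Algebra Number Theory 13 (2019), 1633--1675.

\bibitem[HN]{HN} A.~Hirschowitz and M.~S.~Narasimhan, \emph{Fibr\'es de 't Hooft
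sp\'eciaux et applications}, in: Enumerative geometry and classical algebraic
geometry, Progr. Math. 24, Birkh\"auser, 1982.

\bibitem[Hu]{Hu} X.~Hu, \emph{On singular Hilbert schemes of points: local
structures and tautological sheaves}, arXiv:2101.05236.

\bibitem[Iar]{Iar} A.~Iarrobino, \emph{Reducibility of the families of
0-dimensional schemes on a variety}, Invent. Math. 15 (1972), 72--77.

\bibitem[Jel19]{Jel19} J.~Jelisiejew, \emph{Elementary components of Hilbert
schemes of points}, J. Lond. Math. Soc. 100 (2019), 249--272.

\bibitem[Jel20]{Jel20} J.~Jelisiejew, \emph{Pathologies on the Hilbert scheme of
points}, Invent. Math. 220 (2020), 581--610.

\bibitem[JRS]{JRS} J.~Jelisiejew, R.~Ramkumar and A.~Sammartano, \emph{The Hilbert
scheme of points on a threefold: broken Gorenstein structures and linkage},
arXiv:2409.17009.

\bibitem[JS]{JS} J.~Jelisiejew and {\L}.~Sienkiewicz, \emph{Bia{\l}ynicki-Birula
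decomposition for reductive groups}, J. Math. Pures Appl. 131 (2019), 290--325;
arXiv:1805.11558.

\bibitem[Kat]{Katz} S.~Katz, \emph{The desingularization of
$\mathrm{Hilb}^4\PP^3$ and its Betti numbers}, in: Zero-dimensional schemes
(Ravello, 1992), de Gruyter, 1994.

\bibitem[MT]{MT} J.~Martens and M.~Thaddeus, \emph{Variations on a theme of
Grothendieck}, Compos. Math. 152 (2016), 62--98; arXiv:1210.8161.

\bibitem[OS]{OS} C.~Okonek and H.~Spindler, \emph{Mathematical instanton bundles
on $\PP^{2n+1}$}, J. Reine Angew. Math. 364 (1986), 35--50.

\bibitem[Ols]{Ols} M.~Olsson, \emph{On proper coverings of Artin stacks}, Adv.
Math. 198 (2005), 93--106.

\bibitem[Pin]{Pin} H.~Pinkham, \emph{Deformations of algebraic varieties with
$\Gm$ action}, Ast\'erisque 20 (1974).

\bibitem[Rim]{Rim} D.~S.~Rim, \emph{Equivariant $G$-structure on versal
deformations}, Trans. Amer. Math. Soc. 257 (1980), 217--226.

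\bibitem[Sch]{Sch} M.~Schlessinger, \emph{Functors of Artin rings}, Trans. Amer.
Math. Soc. 130 (1968), 208--222.

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux
coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[Ste]{Ste} R.~Steinberg, \emph{Regular elements of semisimple algebraic
groups}, Publ. Math. IH\'ES 25 (1965), 49--80.

\bibitem[Wey]{Wey} J.~Weyman, \emph{Generic free resolutions and root systems},
Ann. Inst. Fourier 68 (2018), 1241--1296.

\end{thebibliography}

\end{document}
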